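\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,enumitem,tikz,caption,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ninf}[1]{|#1|_{L^\infty}}

\begin{document}

\title{The Fujita exponent and almost sure explosion for the stochastic heat equation with superlinear reaction term and multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the Fujita exponent of $\partial_tu=\Delta u+b(u)+\sigma(u)\dot W$ on $\R^d$, where $b(u)=Au^\beta$ and $\sigma(u)=u^\gamma$ near zero and $\beta,\gamma>1$. The noise has spatial covariance $|x|^{-\alpha}$, or is a space-time white noise with $d=\alpha=1$. The exponent is
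\[
\beta_*=\min\Big\{1+\frac2d,\ 1+\frac{4(\gamma-1)}{2-\alpha}\Big\}.
\]
Below $\beta_*$ every nonzero solution is almost surely unbounded, and explosion, if it is possible at all, has probability one. Above $\beta_*$ every solution, however large its compactly supported initial condition, is global and decays with positive probability. For pure power coefficients with $\beta_*<1+2/d$ we show, in every dimension, that the probability of explosion is zero for $\beta<\beta_*$ and strictly between zero and one for $\beta>\beta_*$. At $\beta=\beta_*$ it jumps from zero to one at a critical value of $A$.
\end{abstract}

\section{Introduction}
We ask how likely it is that a nonnegative solution of
\begin{align}\label{eq:SPDE}
\begin{cases}
\frac{\partial u}{\partial t}(t,x)=\Delta u(t,x)+b(u(t,x))+\sigma(u(t,x))\dot W(t,x), & x\in\R^d,\ t>0,\\
u(0,x)=u_0(x)\ \text{continuous with compact support,}
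\end{cases}
\end{align}
explodes in finite time. The Gaussian noise $\dot W$ is white in time. In space it has the Riesz covariance $|x|^{-\alpha}$, or it is white and $d=\alpha=1$. The model coefficients are
\begin{align}\label{eq:powers}
b(u)=Au^\beta\quad\text{and}\quad\sigma(u)=u^\gamma,\qquad A>0,\quad \beta,\gamma>1.
\end{align}

Without noise the answer is Fujita's theorem \cite{Fujita}, whose critical case was settled in \cite{Hayakawa,KST,AW}. Every nonzero solution explodes if $\beta\le1+2/d$, and small solutions are global if $\beta>1+2/d$. We prove that in the presence of noise the critical exponent is
\begin{align}\label{eq:exponent}
\beta_*:=\min\Big\{1+\frac2d,\ q\Big\},\qquad q:=1+\frac{4(\gamma-1)}{2-\alpha}.
\end{align}
The noise therefore lowers Fujita's exponent exactly when $\gamma<1+\frac{2-\alpha}{2d}$. For \eqref{eq:powers} with space-time white noise we have $q=4\gamma-3$, and our results give the regions of Figure~\ref{fig:1}. Each statement holds for every nonzero $u_0\ge0$.

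\begin{center}
\begin{tikzpicture}[x=2.7cm,y=4.6cm]
\fill[red!20] (1,1.5) rectangle (3,2);
\fill[blue!15] (1,1)--(3,1.5)--(1,1.5)--cycle;
\fill[yellow!25] (1,1)--(4.5,1)--(4.5,2)--(3,2)--(3,1.5)--cycle;
\draw[->] (1,1)--(4.6,1) node[right]{$\beta$};
\draw[->] (1,1)--(1,2.08) node[above]{$\gamma$};
\draw[very thick] (1,1)--(3,1.5)--(3,2);
\draw[dashed] (1,1.5)--(3,1.5);
\draw (3,1)--(3,0.98) node[below]{$3$};
\node[below left] at (1,1) {$1$};
\node[left] at (1,1.5) {$\frac32$};
\node at (2,1.8) {A: probability $1$};
\node at (3.75,1.4) {B: in $(0,1)$};
\node at (1.6,1.38) {C: probability $0$};
\node at (2.2,1.22) {D};
\node at (2,1.56) {E};
\end{tikzpicture}
\captionof{figure}{Probability of explosion on $\R$ with space-time white noise}\label{fig:1}
\end{center}

\begin{itemize}[itemsep=0pt]
\item[(A)] If $\gamma>\frac32$ and $\beta\le3$, solutions explode almost surely.
\item[(B)] If $\beta>\min\{3,4\gamma-3\}$, explosion and global decay both have positive probability.
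\item[(C)] If $\gamma<\frac32$ and $\beta<4\gamma-3$, solutions are almost surely global, but unbounded on $[0,\infty)\times\R$.
\item[(D)] If $\gamma<\frac32$ and $\beta=4\gamma-3$, there is $A_c\in(0,\infty)$ such that explosion has probability zero for $A<A_c$ and one for $A>A_c$.
\item[(E)] If $\gamma=\frac32$ and $\beta=3$, solutions are global with positive probability, in contrast with the deterministic critical case. If $\gamma=\frac32$ and $\beta<3$, explosion has probability zero or one. We do not decide which.
\end{itemize}

On a bounded interval with $b\equiv0$ and white noise, the threshold for explosion is $\gamma=\frac32$ \cite{Mueller1991,Mueller2000,Salins2025}. For colored noise on bounded domains, non-explosion up to $\gamma=1+\frac{2-\alpha}{2d}$ is proved in \cite{SZ2025}. Salins \cite{Salins2026} showed that white noise can also prevent the explosion caused by a reaction term, when $\frac{1+\beta}2<\gamma\le\frac32$. Chen and Zhang \cite{ChenZhang} obtained non-explosion for noise that is constant in space. Building on Joseph and Ovhal \cite{JO}, Salins and Zhang \cite{SZ} proved that on the circle explosion has positive probability when $\beta>4\gamma-3$. They conjectured that it is impossible in the rest of the range $\gamma\le\frac32$. Theorem~\ref{thm:powers}(b) proves the whole-space form of this conjecture in the interior of that region, and proves its analogue in every dimension.

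Explosion with probability one is known when the noise is additive or bounded away from zero \cite{BG,FN,FKN}, and on the line for Lipschitz $\sigma$ and constant initial data \cite{JO}. In those settings the solution cannot decay to zero. For decaying data on $\R^d$ and bounded $\sigma$ vanishing at zero, Chen, Foondun, Huang and Salins \cite{CFHS} proved that suitably large solutions explode with positive probability. The results of Fujita type in \cite{FP,LW} concern blow-up of moments. Dozzi and L\'opez-Mimbela \cite{DL} estimated explosion probabilities on bounded domains for a linear noise driven by one Brownian motion. In \cite{AV} the name ``stochastic Fujita exponent'' denotes a different quantity, a threshold in the local theory for transport noise. We know of no earlier identification of the pathwise Fujita exponent of \eqref{eq:SPDE}.

The exponent $q$ comes from scaling. At height $h$ the noise has an effect of order one after time $h^{1-q}$. It preserves the expected mass, but typically it destroys mass, much as an absorption term $-u^q$ would. We measure this loss with concave functionals, as in the fractional moment method for the parabolic Anderson model \cite{CM,CCKK}. We pass from $L^1$ bounds to $L^\infty$ bounds by the strategy of \cite{Mueller1991,Salins2025}, and we produce explosion by climbing through a sequence of levels, as in \cite{JO,SZ}.

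Non-explosion needs a further idea. The reaction term involves pointwise values of $u$, whereas a colored noise only dissipates local averages. We sum concave functionals of local averages over all dyadic scales, and we bound the reaction term by a weighted count of the space-time boxes on which $u$ is large. A local regularity estimate, in the spirit of \cite{CKN}, bounds this count by the dissipation.

Section~\ref{S:setup} contains the assumptions and main results, and Section~\ref{S:estimates} the estimates that are used throughout. Theorem~\ref{thm:fujita} is proved in Sections~\ref{S:below} and~\ref{S:above}. Theorem~\ref{thm:powers} is proved in Sections~\ref{S:nonexplosion} and~\ref{S:rest}.

\section{Assumptions, definitions and results}\label{S:setup}
Let $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and let $B_r$ be the closed ball of radius $r$ about the origin.

\begin{assumption}\label{a:noise}
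The covariance of $\dot W$ is $\delta(t-s)\Lambda(x-y)$. Either $\Lambda(x)=|x|^{-\alpha}$ with $0<\alpha<\min\{2,d\}$, or $\Lambda=\delta_0$ and $d=\alpha=1$.
\end{assumption}

\begin{assumption}\label{a:coef}
The functions $b,\sigma:[0,\infty)\to[0,\infty)$ are locally Lipschitz, $\sigma>0$ on $(0,\infty)$, and \eqref{eq:powers} holds for $u\in[0,1]$.
\end{assumption}

\begin{assumption}\label{a:data}
The function $u_0$ is continuous, nonnegative, compactly supported and not identically zero.
\end{assumption}

In addition to $q$ and $\beta_*$ we use
\[
a:=\frac{2-\alpha}4,\qquad \zeta:=\frac\alpha2+d(\gamma-1),\qquad \kappa:=\frac1{q-1}-\frac d2 .
\]
These satisfy
\begin{align}\label{eq:identities}
\gamma-1=a(q-1),\qquad 1-\zeta=(2\gamma-2)\kappa .
\end{align}
In particular, the conditions $q<1+2/d$, $\kappa>0$ and $\zeta<1$ are equivalent.

Let $\cC$ be the set of nonnegative continuous functions that decay faster than every exponential. For $u_0\in\cC$, let $u_n$ be the mild solution with the Lipschitz coefficients $b(u_+\wedge n)$ and $\sigma(u_+\wedge n)$, and let $\tau_n=\inf\{t:\ninf{u_n(t)}\ge n\}$. The \textit{local mild solution} is $u=u_n$ on $[0,\tau_n]$, and the \textit{explosion time} is $\tau=\sup_n\tau_n$. We set $u(t)\equiv+\infty$ for $t\ge\tau$, so the event $\{u(t)\ge v\}$ contains $\{\tau\le t\}$. We write $\PP_v$ when $u_0=v$. We say that the equation \textit{can explode} if $\PP_v(\tau<\infty)>0$ for some $v$ satisfying Assumption~\ref{a:data}.

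\begin{theorem}\label{thm:fujita}
Let Assumptions \ref{a:noise}--\ref{a:data} hold.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $\beta<\beta_*$, or that $\beta=1+2/d<q$. Then $\sup_{t<\tau}\ninf{u(t)}=\infty$ almost surely. If the equation can explode, then $\PP(\tau<\infty)=1$.
\item Suppose that $\beta>\beta_*$, or that $\beta=1+2/d=q$. Let
\[
\mathcal D_\theta:=\Big\{\tau=\infty,\ \sup_{t\ge0}(1+t)^\theta\ninf{u(t)}<\infty\Big\}.
\]
If $0<\theta<\frac1{\beta_*-1}$, then $\PP(\mathcal D_\theta)>0$, and $\PP_{\delta u_0}(\mathcal D_\theta)\to1$ as $\delta\downarrow0$. If $\theta>\frac1{\beta_*-1}$, then $\PP(\mathcal D_\theta)=0$. If the equation can explode, then $0<\PP(\tau<\infty)<1$.
\item The equation can explode if $b(u)=Au^\beta$ and $\sigma(u)\le C(u+u^{\gamma'})$ for all $u\ge0$, where $1\le\gamma'<1+a(\beta-1)$.
\end{enumerate}
\end{theorem}

For example, if $b(u)=Au^\beta$ and $\sigma(u)=u\wedge u^\gamma$, then in every dimension explosion is almost sure for $\beta<\beta_*$ and is not almost sure for $\beta>\beta_*$. The only case missing from (a) and (b) is $\beta=q<1+2/d$. There the constant $A$ matters, as the next theorem shows.

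\begin{theorem}\label{thm:powers}
Let Assumptions \ref{a:noise} and \ref{a:data} hold, and let \eqref{eq:powers} hold for all $u\ge0$.
\begin{enumerate}[label=(\alph*)]
\item If $\beta>q$, then $0<\PP(\tau<\infty)<1$.
\item If $\beta<q<1+2/d$, then $\PP(\tau<\infty)=0$.
\item If $\beta=q<1+2/d$, then $\PP(\tau<\infty)$ is $0$ or $1$ and does not depend on $u_0$. There is $A_c\in(0,\infty)$ such that it is $0$ for $A<A_c$ and $1$ for $A>A_c$. If $A$ is small enough, then $\ninf{u(t)}\to0$ almost surely.
\item If $\dot W$ is space-time white noise and $\gamma>\frac32$, then $\PP(\tau<\infty)=1$ for $\beta\le3$, and $0<\PP(\tau<\infty)<1$ for $\beta>3$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark}: We do not determine the probability at $A=A_c$. When $q\ge1+2/d$ and $\beta\le q$, we decide whether the equation with coefficients \eqref{eq:powers} can explode only in case (d).

\medskip
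We use the following standard facts. Write $\cE(g)=\iint g(x)g(y)\Lambda(x-y)dxdy$.

\textit{Existence and regularity} \cite{Dalang,Shiga,SS}. Each $u_n$ is a Markov process with continuous paths in $\cC$. For smooth $\phi$ whose derivatives grow at most exponentially, up to the time $\tau_n$,
\begin{align}\label{eq:weak}
d\langle u,\phi\rangle=\big(\langle u,\partial_t\phi+\Delta\phi\rangle+\langle b(u),\phi\rangle\big)dt+\int\phi\,\sigma(u)W(dxdt).
\end{align}
The martingale part has quadratic variation $\cE(\phi\sigma(u))dt$. Call $u_0\in\cC$ \textit{regular} if it is smooth and $|\nabla u_0|\in\cC$. Every element of $\cC$ lies below a regular one. For regular $u_0$, the usual moment bounds and Kolmogorov's criterion show that
\begin{align}\label{eq:moments}
\sup_{t\le T\wedge\tau_n}\sup_xe^{|x|}\|u(t)\|_{C^a(x+B_1)}\quad\text{has finite moments of all orders.}
\end{align}

\textit{Comparison} \cite{Kotelenez,MuellerSupport,Shiga,ChenHuang}. If two equations have the same $\sigma$ and the same noise, and if $u_0^1\le u_0^2$ and $b^1\le b^2$, then $u^1\le u^2$. The usual proof covers reaction terms with colored noise. One mollifies the noise in space, obtains $\E|(u_n^1-u_n^2)_+|_{L^2}^2=0$ from It\^o's formula and Gronwall's lemma, and removes the mollification.

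\textit{Scaling.} The function $v(t,x)=u(r^2t,rx)/h$ solves \eqref{eq:SPDE}, with a new noise of the same law, and with coefficients
\begin{align}\label{eq:scaling}
r^2b(hv)/h\quad\text{and}\quad r^{2a}\sigma(hv)/h .
\end{align}

The functional $\cE$ is monotone on nonnegative functions. For $g\ge0$ and any ball or cube $\Gamma$ of diameter $r$,
\begin{align}\label{eq:energy}
c\,r^{-\alpha}\Big(\int_\Gamma g\Big)^2\le\cE(g)\le C\ninf g^{\alpha/d}|g|_{L^1}^{2-\alpha/d}.
\end{align}
Positive constants $c$ and $C$ may change from line to line. Spatial integrals without limits are over $\R^d$, and $I(t):=\int u(t,x)dx$.

\section{Estimates for the $L^1$ and $L^\infty$ norms of $u(t,x)$}\label{S:estimates}
For $\ell>0$ let
\[
\|g\|_{(\ell)}:=\ninf g+\ell^a\sup_{x\ne y}\frac{|g(x)-g(y)|}{|x-y|^a}.
\]
The first lemma is a H\"older version of the estimates in \cite{Salins2025,CFHS}. From now on $p>2(d+2)/a$.

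\begin{lemma}\label{lem:conv}
Let $0\le t_1<t_2\le t_1+2\ell^2$, let $\varphi$ be predictable, and let $Z(t,x)=\int_{t_1}^t\int G_{t-s}(x-y)\varphi(s,y)W(dyds)$. Then
\[
\E\sup_{t\in[t_1,t_2]}\|Z(t)\|_{(\ell)}^p\le C_p\,\ell^{2ap-d-2}\,\E\int_{t_1}^{t_2}\int|\varphi|^pdyds .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$ and $t_1=0$. Let $\nu=3a/4$. The factorization formula \cite{DPZ} gives $Z(t)=c\int_0^t(t-s)^{\nu-1}G_{t-s}*Y(s)ds$, where $Y$ is defined like $Z$ with the additional factor $(t-s)^{-\nu}$. Since $\cE(G_t)=Ct^{-\alpha/2}$, the Burkholder--Davis--Gundy and Minkowski inequalities give
\[
\|Y(t)\|_{L^p(\Omega\times\R^d)}^2\le C\int_0^t(t-s)^{-2\nu-\alpha/2}\|\varphi(s)\|_{L^p(\Omega\times\R^d)}^2ds .
\]
As $2\nu+\alpha/2<1$, Young's inequality yields $\E\iint|Y|^p\le C\E\iint|\varphi|^p$. For $t\le2$ we have $\|G_t*g\|_{(1)}\le Ct^{-a/2-d/(2p)}|g|_{L^p}$. Since $\nu-\frac a2-\frac d{2p}>\frac1p$, H\"older's inequality in time finishes the proof.
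\end{proof}

In particular, suppose that $t_2-t_1\le2s$, that $0\le\varphi\le Ch^\gamma$ and that $\int\varphi\,dy\le Ch^\gamma s^{d/2}$. Then Chebyshev's inequality gives
\begin{align}\label{eq:Ztail}
\PP\big(\sup|Z|\ge ch\big)\le C'(h^{q-1}s)^{ap}.
\end{align}

The next result shows that $u$ stays below a curve $h(t)$ for as long as its mass stays below a related curve. It allows $b\equiv0$, in which case we put $A=0$.

\begin{proposition}\label{prop:envelope}
Let $h$ and $s$ be positive continuous functions on $[0,\infty)$. Suppose that $h\le1$ is nonincreasing, that $s(t)\le1+t$ is nondecreasing, and that each changes by at most a factor $D$ on every interval $[t,4t+3]$. There is $c_0=c_0(D,d)\in(0,1)$ with the following property. Put $\mu=c_0hs^{d/2}$ and
\[
\rho:=\inf\{t:\ninf{u(t)}\ge h(t)\},\qquad\rho':=\inf\{t:I(t)\ge\mu(t)\}.
\]
If $u_0\in\cC$, $\ninf{u_0}\le c_0h(0)$ and $A\int_0^\infty h^{\beta-1}dt\le c_0$, then for $T\in(0,\infty]$
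\begin{align}\label{eq:envelope}
\PP(\rho\le\rho'\wedge T,\ \rho<\infty)\le C_{p,D}\int_0^{2T+1}(h^{q-1}s)^{ap}\,\frac{dt}s .
\end{align}
\end{proposition}

\begin{proof}
Let $t_{-1}=t_0=0$ and $t_{j+1}=t_j+s(t_j)$. Then $t_{j+1}\le4t_{j-1}+3$. Suppose that $\rho\le\rho'$ and $\rho\in(t_j,t_{j+1}]$, and write the mild equation for $u(\rho)$ starting from time $t_{j-1}$.

The heat semigroup term is at most $c_0h(0)$ if $j=0$. If $j\ge1$ it is at most $Cs(t_{j-1})^{-d/2}\mu(t_{j-1})=Cc_0h(t_{j-1})$. The reaction term is at most $h(t_{j-1})A\int h^{\beta-1}\le c_0h(t_{j-1})$. For small $c_0$ their sum is at most $h(\rho)/2$. Hence the stochastic convolution of $\sigma(u)\one_{\{t\le\rho\wedge\rho'\}}$ over $[t_{j-1},t_{j+1}]$ reaches $h(t_j)/(2D)$. By \eqref{eq:Ztail} this has probability at most $C(h(t_j)^{q-1}s(t_j))^{ap}$. Summing over the $j$ with $t_j<T$ gives \eqref{eq:envelope}.
\end{proof}

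Small solutions spread at least as fast as the heat flow, up to the time at which the noise becomes effective.

\begin{lemma}\label{lem:spread}
Let $g$ satisfy Assumption~\ref{a:data}. There are constants $c_1,\delta_0\in(0,1]$ and $C$, depending on $g$ but not on $b$, such that if $u_0\in\cC$, $u_0\ge\delta g$, $0<\delta\le\delta_0$ and $T\ge1$, then
\[
\PP\big(u(T)\ge c_1\delta T^{-d/2}\text{ on }B_{\sqrt T}\big)\ge1-C\Theta,\qquad\Theta:=\delta^{2\gamma-2}\int_0^T(1+t)^{-\zeta}dt .
\]
\end{lemma}

\begin{proof}
By comparison we may take $b\equiv0$ and $u_0=\delta g$. We may also assume that $\Theta\le1$. Apply Proposition~\ref{prop:envelope} with $s=1+t$ and $h=K\delta(1+t)^{-d/2}$, where $K=(\ninf g+2|g|_{L^1})/c_0$ and $\delta_0\le1/K$. Then $\mu$ is constant and $\mu\ge2I(0)$. The function
\[
(h^{q-1}s)^{2a}=(K\delta)^{2\gamma-2}(1+t)^{1-\zeta}
\]
is at most $C\Theta$ on $[0,2T+1]$, and so is its integral against $dt/s$. Therefore $\PP(\rho\le\rho'\wedge T)\le C\Theta$.

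Let $\varphi=\sigma(u)\one_{\{t\le\rho\wedge\rho'\}}$. By \eqref{eq:energy},
\begin{align}\label{eq:QV}
\int_0^T\cE(\varphi(t))dt\le C\int_0^Th^{2\gamma-2+\alpha/d}\mu^{2-\alpha/d}dt\le C\delta^2\Theta .
\end{align}
Doob's inequality for the martingale $I(t\wedge\rho\wedge\rho')$ gives $\PP(\rho'\le\rho\wedge T)\le C\Theta$. So it is enough to work on the event $\{\rho\wedge\rho'>T\}$. On this event
\[
\langle u(T/2),G_{T/4}\rangle=\delta\langle g,G_{3T/4}\rangle+\int_0^{T/2}\int G_{3T/4-t}(y)\varphi(t,y)W(dydt).
\]
The first term is at least $c\delta T^{-d/2}$. By \eqref{eq:QV}, the second has variance at most $C\delta^2T^{-d}\Theta$. Moreover $G_{T/2}(x-y)\ge cG_{T/4}(y)$ for $x\in B_{\sqrt T}$. Hence, outside an event of probability $C\Theta$, we have $G_{T/2}*u(T/2)\ge2c_1\delta T^{-d/2}$ on $B_{\sqrt T}$. By \eqref{eq:Ztail}, the stochastic convolution of $\varphi$ over $[T/2,T]$ is smaller than $c_1\delta T^{-d/2}$ in absolute value outside an event of probability $C\Theta^{p/2}\le C\Theta$.
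\end{proof}

We also need two support properties, which we prove by the classical Cameron--Martin argument. Let $\cM(v):=\int v(x)\sum_{i=1}^d\cosh x_i\,dx$.

\begin{lemma}\label{lem:support}
Let $u_0\in\cC$ be nonzero.
\begin{enumerate}[label=(\roman*)]
\item If $v$ satisfies Assumption~\ref{a:data}, then $\PP(u(t)\ge v)>0$ for some $t$. In particular, if the equation can explode, then $\PP(\tau<\infty)>0$.
\item There is $M$ such that for every $\delta>0$ there is $t$ with $\PP(\ninf{u(t)}\le\delta,\ \cM(u(t))\le M)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow of $\dot y=\sigma(y)$. Let $\chi=\Lambda*g$ with $g\in C_c^\infty$, so that $\chi$ is bounded and uniformly continuous. Suppose that $U(s,x):=\Phi_{s\chi(x)}(u_0(x))$ is defined and bounded by $H$ for $s\in[0,1]$. By Girsanov's theorem there is a measure $\mathbb Q_\eps$, equivalent to $\PP$, under which the equation has the additional drift $\eps^{-1}\chi\sigma(u)$ on $[0,\eps]$.

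Stop the solution when it reaches $H+1$. Up to that time, and up to time $\eps$, its expected mass under $\mathbb Q_\eps$ is bounded uniformly in $\eps\le1$. By Lemma~\ref{lem:conv} its stochastic convolution $Z$ satisfies $\E_{\mathbb Q_\eps}\sup|Z|^p\le C\eps^{ap-d/2}\to0$. Since $U$ and $\chi$ are uniformly continuous,
\[
U(s)=G_{\eps s}*u_0+\int_0^sG_{\eps(s-s')}*\big(\chi\sigma(U(s'))\big)ds'+o(1)
\]
uniformly as $\eps\to0$. Gronwall's lemma gives $\ninf{u(\eps s)-U(s)}\le C(o(1)+\sup|Z|)$ up to the stopping time. Consequently
\begin{align}\label{eq:steer}
\sup_{s\le1}\ninf{u(\eps s)-U(s)}\to0\quad\text{in }\mathbb Q_\eps\text{-probability.}
\end{align}
We can choose $\chi\ge0$ as large as we wish on a given ball. Also $\Phi_{-s}\to0$ uniformly on bounded sets as $s\to\infty$, because $\sigma>0$ on $(0,\infty)$.

(i) Take a compactly supported $v_1\in\cC$ with $v_1\ge v+1$ on the support of $v$. By Lemma~\ref{lem:spread} there are $T,c>0$ such that, with positive probability, $u(T)\ge c$ on the support of $v_1$. Choose $\chi\ge0$ with $\Phi_{-\chi}(v_1)\le c$. Apply \eqref{eq:steer} to the initial condition $\Phi_{-\chi}(v_1)$, for which $U(1)=v_1$. The Markov property and comparison give the claim.

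(ii) Choose $\chi\le0$ such that $\Phi_\chi(u_0)\le\delta/2$ everywhere. We may take $H=\ninf{u_0}$. The additional drift is nonpositive. So by \eqref{eq:weak} the $\mathbb Q_\eps$-expectation of $\cM$ of the stopped solution is at most a constant $M/2$ that does not depend on $\chi$ or $\eps$. Now combine Markov's inequality with \eqref{eq:steer}.
\end{proof}

\begin{lemma}\label{lem:01}
Let $E$ be the event $\{\tau<\infty\}$ or an event $\{\sup_t\ninf{u(t)}>H\}$. If $\PP_v(E)\ge c>0$ for all nonzero $v\in\cC$, then $\PP_v(E)=1$ for all such $v$.
\end{lemma}

\begin{proof}
Letting $\delta\to0$ in Lemma~\ref{lem:spread} shows that $u(n)\not\equiv0$ almost surely for every integer $n$. By the Markov property, $\PP_v(E\,|\,\mathcal F_n)\ge c$ almost surely. By L\'evy's zero--one law these conditional probabilities converge to $\one_E$.
\end{proof}

\section{Proof of Theorem \ref{thm:fujita}: Cases (a) and (c)}\label{S:below}
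Fix a Lipschitz function $f$ that is $C^1$ on $[0,4]$, positive on $(0,4)$ and zero elsewhere, with $f(v)\le v^\beta$ and with equality on $[0,3]$. Let $U$ solve
\begin{align}\label{eq:PDE}
\partial_tU=\Delta U+f(U),\qquad U(0)=U_0\in C_c(\R^d),\quad0\le U_0\le1 .
\end{align}
Then $0\le U\le4$. For $h>0$ define
\[
r(h):=(Ah^{\beta-1})^{-1/2},\qquad\lambda(h):=r(h)^{2a}\sup_{0<u\le5h}\frac{\sigma(u)}u .
\]
If \eqref{eq:powers} holds on $[0,5h]$, then
\begin{align}\label{eq:lambda}
\lambda(h)=CA^{-a}h^{a(q-\beta)} .
\end{align}

\begin{lemma}\label{lem:growth}
Suppose that $b(u)=Au^\beta$ on $[0,4h]$ and that $u_0\ge hU_0(\cdot/r)$, where $r=r(h)$. Then for every $S>0$
\[
\PP\big(u(Sr^2,rx)\ge h\,(U(S,x)-\tfrac12)\text{ for all }x\big)\ge1-C\lambda(h)^p,
\]
where $C$ depends on $f$, $U_0$ and $S$, but not on $A$ or $h$.
\end{lemma}

\begin{proof}
By comparison we may replace $b$ by $Ah^\beta f(\cdot/h)$ and $u_0$ by $hU_0(\cdot/r)$. By \eqref{eq:scaling}, $v=u(r^2\cdot,r\cdot)/h$ then has reaction term $f$. Its noise coefficient is at most $\lambda(h)v$ until $v$ reaches $5$. Stop $v$ at that time. Its expected mass is bounded on $[0,S]$, so its stochastic convolution satisfies $\E\sup|Z|^p\le C\lambda(h)^p$ by Lemma~\ref{lem:conv}. Gronwall's lemma gives $|v-U|\le C\sup|Z|$. When the right side is less than $\frac12$, the level $5$ is not reached.
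\end{proof}

Fix a smooth function $\psi$ with $0\le\psi\le1$, supported in $B_1$ and equal to $1$ on the ball of radius $2^{-(\beta-1)/2}$. Let $S$ be the time that the solution of $\dot y=f(y)$ takes to go from $1$ to $3$. If $U_0=\psi(\cdot/R)$, then $U(t,Rx)$ solves \eqref{eq:PDE} with diffusion coefficient $R^{-2}$. As $R\to\infty$ it converges uniformly on $[0,S]\times\R^d$ to the solution of the ordinary differential equation started from $\psi(x)$. So we can fix $R$, independent of $A$, such that $U(S,Rx)\ge\frac52$ wherever $\psi(x)=1$. Define
\[
\Psi_h(x):=h\,\psi\big(x/(Rr(h))\big).
\]
Since $r(2h)=2^{-(\beta-1)/2}r(h)$, Lemma~\ref{lem:growth} shows that
\begin{align}\label{eq:double}
u_0\ge\Psi_h\quad\Longrightarrow\quad\PP\big(u(Sr(h)^2)\ge\Psi_{2h}\big)\ge1-C\lambda(h)^p .
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:fujita}(c)]
For $h\ge1$ we have $\lambda(h)\le Ch^{\gamma'-1-a(\beta-1)}$, and the exponent is negative. Choose $h$ so large that $C\sum_{k\ge0}\lambda(2^kh)^p<1$, and start from $\Psi_h$. By \eqref{eq:double} and the Markov property, with positive probability the solution dominates $\Psi_{2^kh}$ at time $S\sum_{i<k}r(2^ih)^2$ for every $k$. These times are bounded, so $\tau<\infty$ on this event.
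\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fujita}(a)]
Here $\beta<q$. By \eqref{eq:lambda} we can fix $h_0\le\frac15$ such that $C\sum_{k\ge0}\lambda(2^{-k}h_0)^p\le\frac14$, with $C$ as in \eqref{eq:double}. We claim that for every nonzero $u_0\in\cC$ there are $t$ and $h=2^{-k}h_0$ such that
\begin{align}\label{eq:entry}
\PP(u(t)\ge\Psi_h)\ge\tfrac34 .
\end{align}
To prove this, fix $g\le u_0$ satisfying Assumption~\ref{a:data}, and let $c_1$ be as in Lemma~\ref{lem:spread}.

Suppose first that $\beta<1+2/d$. Given $h$, put $T=R^2r(h)^2$ and $\delta=hT^{d/2}/c_1$. Then $\delta=Ch^{1-d(\beta-1)/2}$, and as $h\to0$
\[
\Theta\le C\delta^{2\gamma-2}\big(\log T+T^{1-\zeta}\big)\le C\delta^{2\gamma-2}\log T+Ch^{2a(q-\beta)}\to0 .
\]
So Lemma~\ref{lem:spread} gives \eqref{eq:entry} with $t=T$.

Now suppose that $\beta=1+2/d<q$. Then $\zeta>1$, so we can fix $\delta$ for which the conclusion of Lemma~\ref{lem:spread} has probability at least $\frac78$ for every $T\ge1$. Given a small $h$, define $T$ by $c_1\delta T^{-d/2}=h$. The ratio $R':=\sqrt T/r(h)$ does not depend on $h$. With probability at least $\frac78$ we thus have $u(T)\ge hU_0(\cdot/r(h))$, where $U_0=\psi(\cdot/R')$.

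We now use the hair-trigger theorem \cite[Theorem 3.1]{AW}. It states that if $f$ is as above and $\liminf_{v\downarrow0}v^{-1-2/d}f(v)>0$, then every nonzero solution of \eqref{eq:PDE} tends to $4$ locally uniformly. Choose $S'$ with $U(S')\ge\frac52$ on $B_R$. Since $\lambda(h)\to0$ as $h\to0$, Lemma~\ref{lem:growth} gives \eqref{eq:entry} with $t=T+S'r(h)^2$ for small $h$.

By \eqref{eq:entry}, \eqref{eq:double} and the choice of $h_0$, every nonzero solution dominates $\Psi_{h_0}$ at some deterministic time with probability at least $\frac12$. Hence $\PP_v(E)\ge\frac12\PP_{\Psi_{h_0}}(E)$ for all nonzero $v\in\cC$ and for each event $E$ of Lemma~\ref{lem:01}. By Lemma~\ref{lem:support}(i), the right side is positive for $E=\{\sup_t\ninf{u(t)}>H\}$. It is also positive for $E=\{\tau<\infty\}$ if the equation can explode. Lemma~\ref{lem:01} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:fujita}: Case (b)}\label{S:above}
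Let $h$, $s$, $\mu$, $\rho$ and $\rho'$ be as in Proposition~\ref{prop:envelope}. Before $\rho$ we have $b(u)\le Ah^{\beta-1}u$. Put
\[
k(t):=A\int_0^th^{\beta-1}\le1,\qquad J(t):=e^{-k(t)}I(t).
\]
Then $J\le I\le eJ$, and $J(t\wedge\rho)$ is a nonnegative supermartingale. The next lemma shows how fast the noise destroys mass.

\begin{lemma}\label{lem:mass}
Suppose that $\cM(u_0)\le M$, and let $y(T):=\E[\sqrt{J(T)};\,T<\rho]$. For all $T,L\ge1$ and $m>0$,
\[
y(T)\le C_M\exp\Big(-c\,m^{2\gamma-2}L^{-2\zeta}\int_0^T(1+t)^{-\zeta}dt\Big)+\sqrt m+C_Me^{-cL}.
\]
\end{lemma}

\begin{proof}
Let $I_{\rm out}(t)$ be the mass of $u(t)$ outside $B_{L\sqrt{1+t}}$. For fixed $t$, the function $\phi(t',x)=e^{-t'/(1+t)}\sum_i\cosh(x_i/\sqrt{1+t})$ satisfies $\partial_{t'}\phi+\Delta\phi=0$. By \eqref{eq:weak}, $e^{-k}\langle u,\phi\rangle$ is a supermartingale up to time $\rho$. Hence
\begin{align}\label{eq:out}
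\E[I_{\rm out}(t);\,t<\rho]\le C_Me^{-cL}.
\end{align}
If $t<\rho$ and $I\ge2I_{\rm out}$, then \eqref{eq:energy} and Jensen's inequality on $B_{L\sqrt{1+t}}$ give
\[
\cE(u^\gamma)\ge c\,L^{-2\zeta}(1+t)^{-\zeta}I^{2\gamma}.
\]
Let $\omega(t)=c\,m^{2\gamma-2}L^{-2\zeta}(1+t)^{-\zeta}$. By It\^o's formula, before $\rho$ the drift of $\sqrt J$ is at most
\[
-\tfrac18J^{-3/2}e^{-2k}\cE(u^\gamma)\le-\omega\sqrt J\,\one_{\{J\ge m,\ I\ge2I_{\rm out}\}}\le-\omega\big(\sqrt J-\sqrt m-\sqrt{2I_{\rm out}}\big).
\]
This applies until $J$ hits zero, after which $J$ stays at zero. Multiply $\sqrt J$ by $e^{\Omega(t)}$, where $\Omega(t)=\int_0^t\omega$, stop at $\rho$, and take expectations. By localization, Fatou's lemma and \eqref{eq:out},
\[
e^{\Omega(T)}y(T)\le\sqrt{J(0)}+\big(\sqrt m+C_Me^{-cL}\big)\int_0^T\omega e^{\Omega}dt .
\]
This proves the lemma.
\end{proof}

\begin{proposition}\label{prop:stable}
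Under the hypotheses of Theorem \ref{thm:fujita}(b), let $\theta<\frac1{\beta_*-1}$ and $M,\eps>0$. There is $\delta>0$ such that $\PP(\mathcal D_\theta)\ge1-\eps$ whenever $u_0\in\cC$, $\ninf{u_0}\le\delta$ and $\cM(u_0)\le M$.
\end{proposition}

\begin{proof}
We choose $h$ and $s$ as follows, with a small parameter $\eta>0$.
\begin{itemize}[itemsep=2pt]
\item If $\zeta>1$, let $s=1+t$ and $h=\eta(1+t)^{-d/2}$. Then $\mu$ is constant.
\item If $\zeta=1$, let $s=1+t$ and $h=\eta(1+t)^{-d/2}(\log(e+t))^{-\nu}$, where $\frac d2<\nu<\frac1{2\gamma-2}$. This is possible because $\frac1{2\gamma-2}=\frac d{2-\alpha}$ and $\alpha>0$. Then $\mu=c_0\eta(\log(e+t))^{-\nu}$.
\item If $\zeta<1$, we may assume that $\frac1{\beta-1}<\theta<\frac1{q-1}$. Let $h=\eta(1+t)^{-\theta}$ and $s=(1+t)^\vartheta$, where $0<\vartheta<\theta(q-1)$. Then $\mu=c_0\eta(1+t)^{-\nu}$ with $\nu=\theta-\vartheta d/2>0$. As $\vartheta\uparrow\theta(q-1)$ we have $\nu\to\theta(q-1)\kappa<\kappa$. We choose $\vartheta$ so that $\nu<\kappa$.
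\end{itemize}
In each case $\{\rho=\infty\}\subset\mathcal D_\theta$ and $\int h^{\beta-1}<\infty$. For large $p$, the integral in \eqref{eq:envelope} with $T=\infty$ is finite. Both integrals tend to zero with $\eta$. So we can fix $\eta$ such that $\PP(\rho\le\rho',\,\rho<\infty)\le\eps/2$ for all small $\delta$.

It remains to bound $\PP(\rho'<\rho)$. Note that $I(0)\to0$ as $\delta\to0$, uniformly in $u_0$, because $\cM(u_0)\le M$. If $\zeta>1$, the maximal inequality gives $\PP(\rho'<\rho)\le eI(0)/\mu$, and we are done.

If $\zeta\le1$ we apply Lemma~\ref{lem:mass}, with $\nu'$ slightly larger than $\nu$ and a small $\iota>0$. For $\zeta=1$ take $m=(\log T)^{-\nu'}$ and $L=(\log T)^\iota$. For $\zeta<1$ take $m=T^{-\nu'}$ and $L=T^\iota$. By the upper bounds on $\nu$ and by \eqref{eq:identities}, the quantity in the exponential grows like a positive power of $\log T$ in the first case and of $T$ in the second. In both cases there is $\iota'>0$ such that
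\[
y(T)\le C\mu(T)^{\frac12+\iota'}\quad\text{for large }T,
\]
uniformly in $u_0$. Define $T_j$ by $\mu(T_j)=2^{-j}\mu(0)$. If $T_j<\rho'\le T_{j+1}$ and $\rho'<\rho$, then $J(t\wedge\rho)$ reaches $\mu(T_j)/(2e)$ after time $T_j$. The maximal inequality for the supermartingale $\sqrt{J(t\wedge\rho)}$ gives, for large $j_0$,
\[
\PP(\rho'<\rho)\le C\sqrt{\frac{I(0)}{\mu(T_{j_0})}}+C\sum_{j\ge j_0}\frac{y(T_j)}{\sqrt{\mu(T_j)}}\le C\sqrt{\frac{I(0)}{\mu(T_{j_0})}}+C2^{-\iota'j_0}.
\]
Choose $j_0$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fujita}(b)]
Let $\theta<\frac1{\beta_*-1}$. Proposition~\ref{prop:stable} gives $\PP_{\delta u_0}(\mathcal D_\theta)\to1$. Together with Lemma~\ref{lem:support}(ii) and the Markov property, it gives $\PP(\mathcal D_\theta)>0$ for every $u_0$. The statement about $\PP(\tau<\infty)$ now follows from Lemma~\ref{lem:support}(i).

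Finally let $\theta>\theta'>\frac1{\beta_*-1}=\max\{\frac d2,\frac1{q-1}\}$. Apply Lemma~\ref{lem:spread} with $g=u_0$ and $\delta=T^{d/2-\theta'}$. By \eqref{eq:identities}, $\Theta\to0$ as $T\to\infty$. Hence $\PP(\ninf{u(T)}\ge c_1T^{-\theta'})\to1$, which implies $\PP(\mathcal D_\theta)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:powers}: Non-explosion}\label{S:nonexplosion}
Throughout this section $q<1+2/d$, so $\kappa>0$. For $j\in\mathbb Z$ define the length, height and mass of level $j$ by
\[
\ell_j:=2^{-j},\qquad h_j:=\ell_j^{-2/(q-1)},\qquad m_j:=h_j\ell_j^d=2^{2\kappa j}.
\]
Thus $h_j^{q-1}\ell_j^2=h_j^{\gamma-1}\ell_j^{2a}=1$. We also fix
\[
\nu:=\min\{\gamma-1,\tfrac12\},\qquad\omega:=\min\Big\{\frac\nu2,\frac a{a+d}\Big\},\qquad w_j:=m_j^{1-\omega}.
\]

Let $\rho$ be a bounded stopping time. We consider a nonnegative solution on $[0,\rho]$ of $\partial_tu=\Delta u+\hat b+\hat\sigma\dot W$, where the predictable fields $\hat b$ and $\hat\sigma$ satisfy
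\begin{align}\label{eq:fields}
0\le\hat b\le A_0u^q,\qquad u^\gamma\le\hat\sigma\le e^\gamma u^\gamma,\qquad A_0\le1 .
\end{align}
We assume that $u_0$ is regular, that $u$ is bounded by a constant, and that \eqref{eq:moments} holds on $[0,\rho]$. In the estimates below, $C$ depends only on $d$, $\alpha$ and $\gamma$, and $C(u_0)$ may also depend on $u_0$. Neither depends on $\rho$ or on the bound on $u$.

A \textit{box of level $j$} is a set $Q=[k\ell_j^2,(k+1)\ell_j^2)\times\Gamma$, where $k\ge0$ is an integer and $\Gamma$ is a half-open dyadic cube of side $\ell_j$. Write $n\Gamma$ for the concentric dilate of $\Gamma$, and put
\[
Q':=\big([(k-1)\ell_j^2,(k+1)\ell_j^2]\cap[0,\rho]\big)\times5\Gamma .
\]
Let $\|u\|_Q$ be the supremum, over the times $t\le\rho$ of $Q$, of the norm $\|u(t)\|_{(\ell_j)}$ computed on $3\Gamma$. It is zero if there are no such times. We call $Q$ \textit{active} if $\|u\|_Q>\eps h_j$, where $\eps=\eps(d,\alpha,\gamma)\in(0,1)$ is chosen in Lemma~\ref{lem:count}. Let $N_j$ be the expected number of active boxes of level $j$, and let
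\[
\mathcal N:=\sum_{j\in\mathbb Z}w_jN_j .
\]

\begin{proposition}\label{prop:count}
If $A_0$ is smaller than a constant depending only on $d$, $\alpha$ and $\gamma$, then $\mathcal N\le C(u_0)$. In particular $\PP(\sup_{t\le\rho}\ninf{u(t)}>\eps h_j)\le C(u_0)/w_j$.
\end{proposition}

We first note that $\mathcal N$ is finite. Let $Y$ be the random variable in \eqref{eq:moments}. Up to a constant that may depend on $\eps$ and on the bound on $\rho$, the number of active boxes of level $j$ is at most $(1+\log_+Y)^d$ for $j\le0$. For $j>0$ it is at most $2^{(d+2)j}(1+\log_+Y)^d\one_{\{CY>\eps h_j\}}$. Since $Y$ has all moments, $\mathcal N<\infty$.

Let $\phi(x)=c\,e^{-\sqrt{1+|x|^2}}$, normalized so that $\int\phi=1$. Define the local averages
\[
\phi_j:=\ell_j^{-d}\phi(\cdot/\ell_j),\qquad v_j(t,x):=h_j^{-1}(\phi_j*u(t))(x).
\]
Since $|\nabla\phi|\le\phi$, we have $|\nabla v_j|\le v_j/\ell_j$. For a constant $K\ge1$ chosen in the next lemma, put
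\[
D_j:=\ell_j^{-d-2}\,\E\int_0^\rho\int v_j\one_{\{v_j\ge2K\}}dxdt .
\]
The proposition follows from three lemmas. The first shows that the noise dissipates large local averages.

\begin{lemma}\label{lem:dissipation}
There is $K=K(d,\alpha,\gamma)$ such that
\[
\sum_jw_jD_j\le C(u_0)+CA_0\,\E\int_0^\rho\int u^q\,\Xi\,dxdt,\qquad\Xi:=\sum_jm_j^{-\omega}(1+v_j)^{-\nu}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{align}\label{eq:coercive}
h_j^{-2}\,\cE\big(\phi_j(x-\cdot)\hat\sigma\big)\ge c_2\,\ell_j^{-2}v_j(x)^{2\gamma}.
\end{align}
By scaling and translation we may take $j=0$ and $x=0$. Let $U_n$ be the integral of $u$ over $n+[0,1)^d$, for $n\in\mathbb Z^d$. By \eqref{eq:energy} and Jensen's inequality, $\cE(\phi\hat\sigma)\ge ce^{-2|n|}U_n^{2\gamma}$ for every $n$. Therefore
\[
v_0(0)\le C\sum_ne^{-|n|}U_n\le C\,\cE(\phi\hat\sigma)^{1/(2\gamma)}\sum_ne^{-(1-1/\gamma)|n|}.
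\]
The last sum converges because $\gamma>1$. This proves \eqref{eq:coercive}.

Choose $K\ge1$ with $c_2K^{2\gamma-2}\ge4$. Let $V$ be an increasing concave $C^2$ function such that $V(v)=v$ on $[0,K]$ and $V'(v)=cv^{-\nu}$ on $[2K,\infty)$. Put $F_j:=\ell_j^{-d}\int V(v_j)dx$. Apply It\^o's formula to $V(v_j(t,x))$, using \eqref{eq:weak}, and integrate in $x$. An integration by parts gives
\[
\int V'(v_j)\Delta v_j=\int|V''(v_j)||\nabla v_j|^2\le\ell_j^{-2}\int|V''(v_j)|v_j^2 .
\]
By \eqref{eq:coercive}, the drift of $F_j$ is therefore at most
\[
\ell_j^{-d-2}\int|V''(v_j)|\Big(v_j^2-\frac{c_2}2v_j^{2\gamma}\Big)dx+m_j^{-1}\int\hat b\;\phi_j*V'(v_j)\,dx .
\]
Now $V''=0$ on $[0,K]$, and $2\gamma-1-\nu\ge1$. So the first integrand is at most $-cv_j\one_{\{v_j\ge2K\}}$. For the second term, note that $v_j(y)\ge e^{-|x-y|/\ell_j}v_j(x)$. Since $\nu<1$, this gives $\phi_j*V'(v_j)\le C(1+v_j)^{-\nu}$. The martingale part of $F_j$ is square integrable by \eqref{eq:energy} and \eqref{eq:moments}. As $F_j\ge0$, we obtain
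\[
cD_j\le F_j(0)+CA_0m_j^{-1}\E\int_0^\rho\int u^q(1+v_j)^{-\nu}dxdt .
\]
Multiply by $w_j$ and sum. It remains to check that $\sum_jw_jF_j(0)<\infty$. For $j\ge0$ we have $F_j(0)\le I(0)/m_j$. For $j<0$ we have $v_j(0,x)\le C(u_0)m_j^{-1}e^{-|x|/\ell_j}$ and $V(v)\le Cv^{1-\nu}$, so $F_j(0)\le C(u_0)m_j^{\nu-1}$. The sum converges because $0<\omega<\nu$.
\end{proof}

The second lemma shows that the dissipation controls the number of active boxes.

\begin{lemma}\label{lem:count}
There is $\eps=\eps(d,\alpha,\gamma)$ such that $\mathcal N\le C(u_0)+C\sum_jw_jD_j$.
\end{lemma}

\begin{proof}
Fix a box $Q$ of level $j$ and write $\ell=\ell_j$. Let $\chi(s,y)\in[0,1]$ be a smooth cutoff, obtained from a fixed one by scaling and translation. It equals $1$ when $s\ge(k-\frac12)\ell^2$ and $y\in4\Gamma$. It vanishes when $s\le(k-1)\ell^2$ or $y\notin5\Gamma$. For a time $t\le\rho$ of $Q$ and $x\in3\Gamma$, testing the equation against $\chi(s,y)G_{t-s}(x-y)$ gives
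\begin{align*}
u(t,x)={}&G_t*(\chi(0)u_0)(x)+\int_0^t\int u\,(\partial_s+\Delta_y)\big[\chi G_{t-s}(x-y)\big]dyds\\
&+\int_0^tG_{t-s}*(\chi\hat b)(x)ds+Z(t,x),
\end{align*}
where $Z$ is the stochastic convolution of $\chi\hat\sigma\one_{\{s\le\rho\}}$. The kernel in the second term vanishes within parabolic distance $c\ell$ of $(t,x)$. It is bounded by $C\ell^{-d-2}$, and its $x$-gradient by $C\ell^{-d-3}$. Hence
\begin{align}\label{eq:local}
\|u\|_Q\le\|\chi(0)u_0\|_{(\ell)}+C\ell^{-d-2}\iint_{Q'}u+C\ell^2\sup_{Q'}u^q+\sup_t\|Z(t)\|_{(\ell)},
\end{align}
where the last supremum is over the times of $Q$.

Let $n\ge1$ be an integer to be chosen. If $u\le\eps h_{j+n}$ on $Q'$, the third term in \eqref{eq:local} is at most $C_n\eps^qh_j$. This is less than $\eps h_j/4$ when $\eps$ is small in terms of $n$. So every active box satisfies one of the following:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
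\item $\|\chi(0)u_0\|_{(\ell)}>\eps h_j/4$;
\item $\sup_{Q'}u>\eps h_{j+n}$;
\item $u\le\eps h_{j+n}$ on $Q'$, and $\sup_t\|Z(t)\|_{(\ell)}>\eps h_j/4$;
\item $\iint_{Q'}u\ge c\eps m_j\ell_j^2$.
\end{enumerate}
We bound the contribution of each type to $\mathcal N$.

\textit{Type (i).} This requires $k=0$. Since $u_0$ is regular, there are no such boxes for large $j$. For the other $j$ they lie within distance $C(u_0)(1+|j|)+C\ell_j$ of the origin, so their number is bounded in $j$. Since $\sum_{j\le0}w_j<\infty$, they contribute at most $C(u_0)$.

\textit{Type (ii).} Here $Q'$ meets an active box of level $j+n$. Each box of level $j+n$ meets at most $C_d$ of the sets $Q'$ of level $j$, with $C_d$ independent of $n$. We fix $n$ so that $C_dw_j\le\frac14w_{j+n}$. These boxes then contribute at most $\frac14\mathcal N$.

\textit{Type (iii).} On this event $Z$ coincides with the stochastic convolution of $\chi\hat\sigma\one_{\{s\le\rho,\ u\le\eps h_{j+n}\}}$. By Lemma~\ref{lem:conv} and the bounded overlap of the sets $Q'$, the expected number of such boxes is at most
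\[
C(\eps h_j)^{-p}\ell_j^{2ap-d-2}\,\E\int_0^\rho\int u^{\gamma p}\one_{\{u\le\eps h_{j+n}\}}dxdt .
\]
The set $\{t\le\rho,\ u>\eps h_i\}$ is covered by active boxes of level $i$, so its expected volume is at most $N_i\ell_i^{d+2}$. Split the integral according to $\eps h_i<u\le\eps h_{i+1}$, and use $h_j^{\gamma-1}\ell_j^{2a}=1$. The bound becomes
\[
C\eps^{(\gamma-1)p}\sum_{i<j+n}(h_i/h_j)^{\gamma p}\,2^{(d+2)(j-i)}N_i .
\]
Fix $p$ with $\frac{2\gamma p}{q-1}>d+2+2\kappa$. Multiplying by $w_j$ and summing over $j$ gives at most $C_n\eps^{(\gamma-1)p}\mathcal N$. We fix $\eps$ so that this is at most $\frac14\mathcal N$.

\textit{Type (iv).} Let $i=j-n'$ with $n'\ge1$. For $x\in\Gamma$ we have $v_i(t,x)\ge cm_i^{-1}\int_{5\Gamma}u(t)$. So the integral of $v_i(\cdot,x)$ over the times of $Q'$ is at least $c\eps(m_j/m_i)\ell_j^2$. Fix $n'$ so that this is at least $8K\ell_j^2$. The time interval has length at most $2\ell_j^2$, and therefore
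\[
\iint_{Q'}v_i\one_{\{v_i\ge2K\}}\ge4K\ell_j^{d+2}.
\]
By bounded overlap, the expected number of such boxes is at most $CD_{j-n'}$.

Altogether $\mathcal N\le C(u_0)+\frac12\mathcal N+C\sum_jw_jD_j$. Since $\mathcal N$ is finite, the lemma follows.
\end{proof}

The third lemma shows that the active boxes control the reaction term.

\begin{lemma}\label{lem:reaction}
We have $\E\int_0^\rho\int u^q\,\Xi\,dxdt\le C\mathcal N$.
\end{lemma}

\begin{proof}
Fix $(t,x)$ with $t\le\rho$ and $u(t,x)>0$. The box of level $j$ that contains this point is active for all very negative $j$, because $h_j\to0$. It is inactive for all large $j$, by \eqref{eq:moments}. Let $J$ be the smallest level at which it is inactive, and put $z=u(t,x)/(\eps h_J)\in(0,1]$.

The H\"older bound on this box gives $u(t,\cdot)\ge u(t,x)/2$ on the ball of radius $(z/2)^{1/a}\ell_J$ about $x$. Hence
\[
v_j(t,x)\ge\bar m/m_j\quad\text{for }j\le J,\qquad\text{where }\bar m:=c\,z^{1+d/a}m_J\le m_J .
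\]
Because $0<\omega<\nu$,
\[
\Xi(t,x)\le\sum_jm_j^{-\omega}\min\{1,(m_j/\bar m)^\nu\}\le C\bar m^{-\omega}.
\]
Since $\omega(1+d/a)\le1<q$, it follows that at $(t,x)$
\[
u^q\,\Xi\le Cz^{q-\omega(1+d/a)}h_J^qm_J^{-\omega}\le Ch_J^qm_J^{-\omega}=Cw_J\ell_J^{-d-2}.
\]
The point $(t,x)$ lies in an active box of level $J-1$, whose volume is $\ell_{J-1}^{d+2}$. Integrating over $(t,x)$ and taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
The three lemmas give $\mathcal N\le C(u_0)+CA_0\mathcal N$. Take $A_0\le1/(2C)$ and use $\mathcal N<\infty$. If $u$ exceeds $\eps h_j$ before time $\rho$, then some box of level $j$ is active, which gives the second claim.
\end{proof}

From now on $A_0$ is fixed as in Proposition~\ref{prop:count}.

\begin{proof}[Proof of Theorem \ref{thm:powers}(b)]
Since $1<\beta<q$, there is $L>0$ with $Au^\beta\le e^{-q}A_0u^q+Lu$ for all $u\ge0$. Let $u_0\in\cC$, and let $\bar u$ be the solution with this larger reaction term and a regular initial condition above $u_0$. Let $\bar\tau_n$ be its hitting times. Then $e^{-Lt}\bar u$ satisfies \eqref{eq:fields} up to time $\rho=\bar\tau_n\wedge L^{-1}$. By Proposition~\ref{prop:count}, $\PP(\bar\tau_n\le L^{-1})\to0$ as $n\to\infty$. By comparison, $\tau>L^{-1}$ almost surely for every $u_0\in\cC$. The Markov property gives $\tau=\infty$ almost surely.
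\end{proof}

\section{Proof of Theorem \ref{thm:powers}: Cases (a), (c) and (d)}\label{S:rest}

\begin{proof}[Proof of Theorem \ref{thm:powers}(a) and (d)]
If $\beta>q$, then $\beta>\beta_*$ and $\gamma<1+a(\beta-1)$. So (a) follows from parts (b) and (c) of Theorem~\ref{thm:fujita}.

For (d) we use two known results. Mueller \cite{Mueller2000} proved that for $\gamma>\frac32$, nonzero nonnegative solutions of $\partial_tu=\partial_x^2u+u^\gamma\dot W$ on an interval with Dirichlet boundary conditions explode with positive probability. By \cite[Theorem 2.1]{JO}, for Lipschitz coefficients with $\sigma(0)=0$ and $b\ge0$, the solution on $\R$ dominates the Dirichlet solution with the same noise and initial condition. The two normalizations of the Laplacian are matched by rescaling. Applying this to the cutoff equations, and then adding the reaction term by comparison, shows that \eqref{eq:SPDE} can explode. Since $q>3=\beta_*$, Theorem~\ref{thm:fujita} gives (d).
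\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:powers}(c)]
Here $\beta=q$ and $\kappa>0$. By \eqref{eq:scaling}, the equation is invariant under
\begin{align}\label{eq:invariance}
u\mapsto L^{2/(q-1)}u(L^2t,Lx),\qquad L>0,
\end{align}
and under translations. We use $\psi$, $R$, $S$ and $\Psi_h$ from Section~\ref{S:below}, and Lemma~\ref{lem:spread} with $g=\psi$. By \eqref{eq:identities}, in that lemma
\begin{align}\label{eq:Theta}
\Theta\le C(\delta T^\kappa)^{2\gamma-2}.
\end{align}

\textit{Step 1: the zero--one law.} Suppose that the equation can explode. After a translation and a scaling, any nonzero $u_0\in\cC$ dominates $\delta\psi$ for all small $\delta$. Take $\delta=\eta T^{-\kappa}$ with $T$ large, where $\eta>0$ is a small constant independent of $u_0$. By Lemma~\ref{lem:spread} and \eqref{eq:Theta}, with probability at least $\frac12$,
\[
u(T)\ge c_1\eta\,T^{-1/(q-1)}\psi(\cdot/\sqrt T).
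\]
The right side is the image of $c_1\eta\psi$ under \eqref{eq:invariance}. Hence $\PP_{u_0}(\tau<\infty)\ge\frac12\PP_{c_1\eta\psi}(\tau<\infty)$, and this is positive by Lemma~\ref{lem:support}(i). By Lemma~\ref{lem:01}, explosion is almost sure for every $u_0$. The probability of explosion is nondecreasing in $A$ by comparison. So a threshold $A_c\in[0,\infty]$ exists.

\textit{Step 2: small $A$.} Let $A\le A_0$. By comparison we may take $u_0$ regular. Proposition~\ref{prop:count} with $\rho=\tau_n\wedge n$ gives $\tau=\infty$ almost surely, so $A_c\ge A_0$. By monotone convergence, at each level only finitely many boxes in $[0,\infty)\times\R^d$ are active. Hence $\ninf{u(t)}\to0$ almost surely.

\textit{Step 3: large $A$.} Put $h_*=(R^2/A)^{1/(q-1)}$, which tends to zero as $A\to\infty$. The constants in this step do not depend on $A$. Call $mL^{-d}\psi(\cdot/L)$ a \textit{seed of size $m$} if $mL^{2\kappa}\le h_*$. The functions $\Psi_h$ are exactly the seeds for which equality holds, and doubling $h$ multiplies their size by $2^{\kappa(q-1)}>1$. By \eqref{eq:lambda}, $\lambda(h)=Ch_*^{\gamma-1}$ for every $h$.

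We claim that, starting above a seed of size $m$, there is a deterministic time $T'\le C(h_*/m)^{1/\kappa}$ at which $u$ dominates a seed of size $2^\xi m$. Here $\xi\le1$ is a random integer with
\begin{align}\label{eq:xi}
\PP(\xi\le-k)\le Ch_*^{2\gamma-2}\,2^{-(2\gamma-2)k},\qquad k\ge0 .
\end{align}
The claim is invariant under \eqref{eq:invariance}, so we may assume that $L=1$ and $m\le h_*\le\delta_0$.

Define $T\ge1$ by $c_1mT^\kappa=h_*$. By Lemma~\ref{lem:spread} and \eqref{eq:Theta}, outside an event of probability $Ch_*^{2\gamma-2}$, the function $u(T)$ dominates the $\Psi_h$ of size $c_1m$. A fixed number of applications of \eqref{eq:double} then produces a seed of size $2m$ at a deterministic time $T'\in[T,CT]$. The total probability of failure is at most $Ch_*^{2\gamma-2}$.

To control what happens after a failure, apply Lemma~\ref{lem:spread} on the whole interval $[0,T']$, with $\delta=2^{-k}m/c_1$. For $k$ larger than a constant $k_0$ we have $\delta\le m$, and $2^{-k}m(T')^{-d/2}\psi(\cdot/\sqrt{T'})$ is a seed of size $2^{-k}m$. By \eqref{eq:Theta}, $u(T')$ fails to dominate it with probability at most $Ch_*^{2\gamma-2}2^{-(2\gamma-2)k}$. This proves \eqref{eq:xi}.

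For large $A$, \eqref{eq:xi} shows that $\xi$ stochastically dominates a fixed integrable random variable with positive mean. Start from a seed and iterate the claim. The successive times take countably many values, so the Markov property applies. By the strong law of large numbers, the successive sizes $m^{(n)}$ almost surely grow exponentially. The total time, which is at most $C\sum_n(h_*/m^{(n)})^{1/\kappa}$, is therefore finite. A seed of size $m$ has height at least $m(m/h_*)^{d/(2\kappa)}$, so the heights tend to infinity. Hence $\tau<\infty$ almost surely, and $A_c<\infty$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AV} A. Agresti and M. Veraar. Reaction-diffusion equations with transport noise and critical superlinear diffusion: local well-posedness and positivity. \textit{J. Differ. Equ.}, 368:247--300, 2023.
\bibitem{AW} D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \textit{Adv. Math.}, 30:33--76, 1978.
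\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg. Partial regularity of suitable weak solutions of the Navier--Stokes equations. \textit{Comm. Pure Appl. Math.}, 35:771--831, 1982.
\bibitem{CM} R. Carmona and S. Molchanov. Parabolic Anderson problem and intermittency. \textit{Mem. Amer. Math. Soc.}, 108(518), 1994.
\bibitem{CCKK} L. Chen, M. Cranston, D. Khoshnevisan, and K. Kim. Dissipation and high disorder. \textit{Ann. Probab.}, 45:82--99, 2017.
\bibitem{CFHS} L. Chen, M. Foondun, J. Huang, and M. Salins. Global solution for superlinear stochastic heat equation on $\R^d$ under Osgood-type conditions. arXiv:2310.02153.
\bibitem{ChenHuang} L. Chen and J. Huang. Comparison principle for stochastic heat equation on $\R^d$. \textit{Ann. Probab.}, 47:989--1035, 2019.
\bibitem{ChenZhang} Y. Chen and T. Zhang. Non-blow-up of stochastic heat equations by noise. arXiv:2609.13963.
\bibitem{DPZ} G. Da Prato and J. Zabczyk. \textit{Stochastic Equations in Infinite Dimensions}. Cambridge University Press, second edition, 2014.
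\bibitem{Dalang} R. C. Dalang. Extending the martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s. \textit{Electron. J. Probab.}, 4, no. 6, 1999.
\bibitem{DL} M. Dozzi and J. A. L\'opez-Mimbela. Finite-time blowup and existence of global positive solutions of a semi-linear SPDE. \textit{Stochastic Process. Appl.}, 120:767--776, 2010.
\bibitem{BG} J. Fern\'andez Bonder and P. Groisman. Time-space white noise eliminates global solutions in reaction-diffusion equations. \textit{Phys. D}, 238:209--215, 2009.
\bibitem{FKN} M. Foondun, D. Khoshnevisan, and E. Nualart. Instantaneous everywhere-blowup of parabolic SPDEs. \textit{Probab. Theory Related Fields}, 190:601--624, 2024.
\bibitem{FN} M. Foondun and E. Nualart. The Osgood condition for stochastic partial differential equations. \textit{Bernoulli}, 27:295--311, 2021.
\bibitem{FP} M. Foondun and R. Parshad. On non-existence of global solutions to a class of stochastic heat equations. \textit{Proc. Amer. Math. Soc.}, 143:4085--4094, 2015.
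\bibitem{Fujita} H. Fujita. On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$. \textit{J. Fac. Sci. Univ. Tokyo Sect. I}, 13:109--124, 1966.
\bibitem{Hayakawa} K. Hayakawa. On nonexistence of global solutions of some semilinear parabolic differential equations. \textit{Proc. Japan Acad.}, 49:503--505, 1973.
\bibitem{JO} M. Joseph and S. Ovhal. Blowup for the multiplicative stochastic heat equation with superlinear drift. arXiv:2511.23403.
\bibitem{KST} K. Kobayashi, T. Sirao, and H. Tanaka. On the growing up problem for semilinear heat equations. \textit{J. Math. Soc. Japan}, 29:407--424, 1977.
\bibitem{Kotelenez} P. Kotelenez. Comparison methods for a class of function valued stochastic partial differential equations. \textit{Probab. Theory Related Fields}, 93:1--19, 1992.
\bibitem{LW} G. Lv and J. Wei. Global existence and non-existence of stochastic parabolic equations. arXiv:1902.07389.
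\bibitem{Mueller1991} C. Mueller. Long time existence for the heat equation with a noise term. \textit{Probab. Theory Related Fields}, 90:505--517, 1991.
\bibitem{MuellerSupport} C. Mueller. On the support of solutions to the heat equation with noise. \textit{Stoch. Stoch. Rep.}, 37:225--245, 1991.
\bibitem{Mueller2000} C. Mueller. The critical parameter for the heat equation with a noise term to blow up in finite time. \textit{Ann. Probab.}, 28:1735--1746, 2000.
\bibitem{Salins2025} M. Salins. Solutions to the stochastic heat equation with polynomially growing multiplicative noise do not explode in the critical regime. \textit{Ann. Probab.}, 53:223--238, 2025.
\bibitem{Salins2026} M. Salins. Global solutions to the stochastic heat equation with superlinear accretive reaction term and polynomially growing multiplicative white noise coefficient. \textit{Stoch. Partial Differ. Equ. Anal. Comput.}, 14:109--132, 2026.
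\bibitem{SZ2025} M. Salins and Y. Zhang. Nonexplosion for a large class of superlinear stochastic parabolic equations, in arbitrary spatial dimension. \textit{Stoch. Partial Differ. Equ. Anal. Comput.}, 2025.
\bibitem{SZ} M. Salins and Y. Zhang. Positive probability of explosion for stochastic heat equation with superlinear accretive reaction term and polynomially growing multiplicative noise. arXiv:2605.11319.
\bibitem{SS} M. Sanz-Sol\'e and M. Sarr\`a. H\"older continuity for the stochastic heat equation with spatially correlated noise. In \textit{Seminar on Stochastic Analysis, Random Fields and Applications III}, pages 259--268. Birkh\"auser, 2002.
\bibitem{Shiga} T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \textit{Canad. J. Math.}, 46:415--437, 1994.
\end{thebibliography}

\end{document}
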